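\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathcal F}}
\def\E{{\mathcal E}}
\def\G{{\mathcal G}}
\def\P{{\mathcal P}}
\def\I{{\mathcal I}}
\def\dbar{\bar\partial}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The Brunn-Minkowski inequality on complex tori]
{The complex Brunn-Minkowski inequality on tori, Gaussian Gabor frames
and syzygies of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $\omega$ a flat K\"ahler form of volume greater than $(n+1)^n$ on an
$n$-dimensional complex torus, we find an $\omega$-plurisubharmonic
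function $\psi$ such that $e^{-\psi}$ fails to be integrable precisely
along a proper subgroup. The function comes from an extremal ray of
bounded geodesics, which is unique by convexity. This determines, up to a
dilation by $\sqrt e$ in every dimension, which lattices are interpolating
for the Fock space and which generate Gaussian Gabor frames. A sharper
statement for projective tori proves the conjecture of Ito and Lozovanu on
syzygies of abelian varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be a lattice in $\C^n$, of covolume $|\Lambda|$, and let $X$
be the torus $\C^n/\Lambda$. We give $X$ the flat K\"ahler form
$\omega=dd^c\pi|z|^2$, where $dd^c=\frac{i}{2\pi}\partial\dbar$, so that
$$
V:=\int_X\omega^n=n!\,|\Lambda|.
$$
For an $\omega$-plurisubharmonic function $\psi$ we write $N(\psi)$ for
the set of points near which $e^{-\psi}$ is not integrable. If $V$ is
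large one can make $N(\psi)$ nonempty by concentrating mass at a point.
Applications of $L^2$-methods require in addition some control of the rest
of $N(\psi)$, and this is usually the hard part. Our first result says
that the whole set can be taken to be a group.

\begin{thm}\label{main}
Assume that $V>(n+1)^n$. Then there are a closed complex subgroup
$G\neq X$ of $X$ and a $G$-invariant $\omega$-plurisubharmonic function
$\psi$ with $N(\psi)=G$.
\end{thm}

The proof is modelled on Berndtsson's proof of the Bando-Mabuchi theorem
in \cite{B2}. There, two minimizers of the Ding functional are joined by a
bounded geodesic. The functional is convex along it by the complex
Brunn-Minkowski inequality, and the case of equality shows that the
minimizers differ by an automorphism. We run a similar argument at
infinity. In the Ding functional we replace the reciprocal of the volume
$\int e^{-\varphi}$ by a Bergman kernel at the origin. The functional
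remains convex, and when $V>(n+1)^n$ it is unbounded from below. It then
has a unique ray of steepest descent. Translating this ray by one of its
most singular points gives another ray which is just as steep, and hence
the same ray. So these points form a group.

\medskip

Our motivation comes from interpolation in the Fock space $\F(\C^n)$ of
entire functions with
$$
\|f\|^2=\int_{\C^n}|f|^2e^{-\pi|z|^2}<\infty .
$$
A set $\Lambda$ is {\it interpolating} if for each $c\in\ell^2(\Lambda)$
there is an $f$ with $f(\lambda)e^{-\pi|\lambda|^2/2}=c_\lambda$ for all
$\lambda$ and $\|f\|\leq C\|c\|$. In one variable a lattice is
interpolating if and only if $|\Lambda|>1$, see \cite{SW} and \cite{Ly}.
In several variables no condition on $|\Lambda|$ alone is sufficient, as
product lattices show, and it has been an open problem to find a criterion
of density type that applies to all lattices, see \cite{G} and \cite{GL}.

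Call a complex subspace $W$ of $\C^n$ a {\it $\Lambda$-subspace} if
$\Lambda\cap W$ has full rank in $W$, and let $|\Lambda\cap W|$ be its
covolume there. Call $\Lambda$ {\it polarized} if some positive multiple
of the symplectic form $\Im\langle\cdot,\cdot\rangle$ takes integer values
on $\Lambda\times\Lambda$.

\begin{thm}\label{interp}
Let $\Lambda$ be any lattice in $\C^n$.

(i) If $|\Lambda\cap W|>(d+1)^d/d!$ for every $\Lambda$-subspace $W$ of
dimension $d\geq1$, then $\Lambda$ is interpolating.

(ii) If $\Lambda$ is polarized, the constant in (i) can be replaced by
$d^d/d!$.

(iii) If $\Lambda$ is interpolating, then $|\Lambda\cap W|\geq1$ for every
$\Lambda$-subspace $W\neq0$.
\end{thm}

Part (iii) is a simple consequence of the known density theorem and is
included for comparison. Since $(d+1)^d/d!<e^d$, the number
$$
\rho(\Lambda)=\inf_W|\Lambda\cap W|^{1/\dim W}
$$
decides the question up to a factor that does not depend on the dimension:
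$\rho\geq1$ is necessary and $\rho\geq e$ is sufficient. We shall see in
section 7 that some gap of this kind is unavoidable. For $n=1$, part (ii)
is the sharp sufficient condition mentioned above.

By duality we get a criterion for frames. Identify $(x,\xi)\in\R^{2n}$
with $x+i\xi\in\C^n$. The Gaussian Gabor system of a lattice $\Gamma$
consists of the functions $e^{2\pi i\xi\cdot t}e^{-\pi|t-x|^2}$ on $\R^n$,
for $(x,\xi)\in\Gamma$.

\begin{cor}\label{gabor}
Consider those orthogonal projections of $\Gamma$ on nonzero complex
subspaces that are discrete, and let $d$ denote the dimension of the
subspace. If each of them has density greater than $(d+1)^d/d!$, then the
Gaussian Gabor system of $\Gamma$ is a frame for $L^2(\R^n)$. If it is a
frame, each of them has density at least $1$.
\end{cor}

The closest earlier work is by Luef and Wang, \cite{LW}, who brought
K\"ahler geometry to this problem. They give sufficient conditions in
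terms of Seshadri and Buser-Sarnak invariants, and prove that
$|\Lambda|>n^n/n!$ suffices when $X$ has no proper subvarieties of
positive dimension. For those lattices their constant is slightly better
than the one in (i). The point of Theorem \ref{interp} is that $X$ may
have arbitrary subvarieties, and that only the subtori matter.

\medskip

The same phenomenon has been conjectured in algebraic geometry. Recall
that an ample line bundle $L$ has property $(N_p)$ if it embeds the
variety as a projectively normal one, whose ideal, for $p\geq 1$, is
generated by quadrics with linear syzygies up to step $p$. The next
statement was proposed by Ito, \cite{I1}, see also Lozovanu, \cite{Lo}.

\begin{thm}\label{syz}
Let $L$ be an ample line bundle on a complex abelian variety and let
$p\geq0$. Assume that
$$
L^d\cdot B>\big((p+2)d\big)^d
$$
for every abelian subvariety $B$ of dimension $d\geq1$. Then $L$ has
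property $(N_p)$.
\end{thm}

The use of multiplier ideals for this problem goes back to Lazarsfeld,
Pareschi and Popa, \cite{LPP}. Theorem \ref{syz} was known in dimensions
up to three, by work of K\"uronya-Lozovanu, \cite{KL}, and Ito, \cite{I1},
\cite{I2}. In general, the best result we know of is that of Jiang,
\cite{J}, which loses a factor $2$ in $p+2$. We deduce Theorem \ref{syz}
from Theorem \ref{interp} (ii) and a criterion of Caucci, \cite{Ca}.

Several other ideas in the proofs have earlier sources. The number
$(n+1)^n$ arises as in Fujita's bound for the volume of K\"ahler-Einstein
Fano manifolds, \cite{Fu}. Uniqueness of steepest rays is a general
feature of nonpositive curvature, see \cite{CL}, and was used in K\"ahler
geometry by Xia, \cite{X}. Legendre transforms of rays were introduced by
Ross and Witt Nystr\"om, \cite{RWN}, and Lemma \ref{slope} below is a
relative of results in \cite{B3} and \cite{DZ}. In the projective case we
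use Zhuang's work on minimal destabilizing centers, \cite{Z}. The recent
papers \cite{H} and \cite{O} on Fujita's freeness conjecture give bounds
of the same linear order for adjoint bundles on general projective
manifolds; we do not use them.

\section{Preliminaries}

\subsection{Notation and $L^2$-methods}
Functions on $X$ are identified with periodic functions on $\C^n$. Thus
$\varphi$ is $\omega$-plurisubharmonic ($\omega$-psh) if
$\pi|z|^2+\varphi$ is plurisubharmonic, and we put
$\omega_\varphi=\omega+dd^c\varphi$. Integrals over open sets in $\C^n$
are with respect to Lebesgue measure, and $U$ is the unit ball.

We use the following standard facts, see \cite{De}. The set $N(\psi)$ is
analytic; we let it be the whole space if $\psi\equiv-\infty$. If $\phi$
is plurisubharmonic in $U$ and $e^{-\phi}$ is integrable near $0$, there
is by the H\"ormander-Bombieri theorem a holomorphic $f$ in $U$ with
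$f(0)=1$ and $\int_U|f|^2e^{-\phi}<\infty$. Finally, let $\phi$ be
plurisubharmonic in a pseudoconvex domain on which the last coordinate
$\zeta$ is bounded by $1$. By the Ohsawa-Takegoshi theorem, a holomorphic
function in $L^2(e^{-\phi})$ on a slice $\zeta=\zeta_0$ extends to the
domain, with its norm multiplied by at most an absolute constant. In
particular, if the restriction of $e^{-\phi}$ to a complex affine subspace
is integrable near a point, then so is $e^{-\phi}$.

\subsection{Bounded geodesics}
Any two bounded $\omega$-psh functions are joined by a bounded geodesic
$\varphi_s$, $0\leq s\leq R$, see \cite{B2}, section 2.2. It is the upper
envelope of the $\omega$-psh functions on $X\times\{0<\Re s<R\}$ that lie
below the given boundary values. It is jointly $\omega$-psh, depends only
on $\Re s$, and is convex and uniformly Lipschitz in $s$. The energy
$$
\E(\varphi)=\frac1{(n+1)V}\sum_{j=0}^n
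\int_X\varphi\,\omega_\varphi^j\wedge\omega^{n-j}
$$
is affine along bounded geodesics.

Let $d$ be the Mabuchi distance, defined by the $L^2$-norms of the
probability measures $\omega_\varphi^n/V$. The next result is due to
Darvas, \cite{D1}, \cite{D2}.

\begin{thm}\label{darvas}
The completion of the space of K\"ahler potentials under $d$ is a
{\rm CAT(0)} space. It consists of $\omega$-psh functions and contains the
bounded ones, and the geodesic between two bounded functions is the
bounded geodesic. Moreover $d(\varphi,\varphi')\leq\sup|\varphi-\varphi'|$,
and convergence for $d$ implies convergence in $L^1$ and convergence of
$\E$.
\end{thm}

We need two consequences of the CAT(0) property. If $\mu$ is the midpoint
of $\varphi$ and $\varphi'$, then
\be\label{mid}
d(0,\mu)^2\leq\tfrac12d(0,\varphi)^2+\tfrac12d(0,\varphi')^2
-\tfrac14d(\varphi,\varphi')^2.
\ee
If $\varphi_s$ and $\varphi'_s$ are geodesics starting at $0$, then
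\be\label{cone}
d(\varphi_s,\varphi'_s)\leq\frac sR\,d(\varphi_R,\varphi'_R),
\qquad 0\leq s\leq R.
\ee

Let $\P_R$ be the set of $\omega$-psh functions with
$-R\leq\varphi\leq0$. It is complete for $d$, and it contains the geodesic
between any two of its points. If $\varphi_s$ is the geodesic from $0$ to
$\varphi_R\in\P_R$, then $\varphi_s\in\P_s$. Indeed, $-\Re s$ is a
competitor in the envelope, and $\varphi_s\leq0$ by convexity.

\subsection{The Bergman kernel}
For a bounded $\omega$-psh function $\varphi$ and $z\in X$ we put
$$
K_\varphi(z)=\sup_f
\frac{|f(0)|^2}{\int_U|f(w)|^2e^{-\pi|w|^2-\varphi(z+w)}},
\qquad
L_z(\varphi)=\log K_\varphi(z)-\log K_0(z),
$$
where $f$ runs over the nonzero square integrable holomorphic functions in
$U$. Clearly $L_z$ is increasing and $L_z(\varphi+c)=L_z(\varphi)+c$ for
constants $c$. Each quotient is continuous under bounded convergence in
$L^1$, so $L_z$ is lower semicontinuous on $\P_R$.

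The local form of the complex Brunn-Minkowski inequality, \cite{B1},
Theorem 1.1, concerns a plurisubharmonic weight on a pseudoconvex domain
of points $(s,w)$. It says that the logarithm of the weighted Bergman
kernel of the slice over $s$, taken on the diagonal, is plurisubharmonic
in $(s,w)$. We apply it to the product of a strip and $U$, with the weight
$\pi|w|^2+\varphi_{\Re s}(z+w)$, and get the following.

\begin{prop}\label{convex}
The function $L_z$ is convex along bounded geodesics.
\end{prop}

Our substitute for the Ding functional is
$$
\G(\varphi)=L_0(\varphi)-\E(\varphi).
$$
It is convex along bounded geodesics and vanishes on constants. On $\P_R$
it is lower semicontinuous and satisfies $|\G|\leq R$.

\section{The general case}

In this section we prove Theorem \ref{main}. Put $a=V^{1/n}$ and
$$
\kappa=\frac12\Big(\frac n{n+1}-\frac na\Big),
$$
which is positive by our assumption. We first check that $\G$ decreases at
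a linear rate in some direction.

\begin{lma}\label{test}
For each $R>0$ there is a $\varphi\in\P_R$ with
$\G(\varphi)\leq-2\kappa R+C$, where $C$ does not depend on $R$.
\end{lma}

\begin{proof}
Fix $r<1$ so small that the closed ball $|z|\leq r$ embeds in $X$. Let
$$
u=\max\big(a\log(|z|^2/r^2),-R\big)
$$
in this ball, and $u=0$ on the rest of $X$. For $0\leq\theta\leq1$ let
$p_\theta$ be the largest $\omega$-psh function below $\theta u$. We take
$\varphi=p_1$, which lies in $\P_R$.

We have $\varphi=-R$ on the ball $|z|^2\leq r^2e^{-R/a}$. The mean value
inequality on this ball gives
\be\label{Lbound}
L_0(\varphi)\leq-R+nR/a+C.
\ee

Since $u$ is continuous, $\omega_{p_\theta}^n$ is carried by the set where
$p_\theta=\theta u$, and
$$
\frac d{d\theta}\E(p_\theta)=\frac1V\int_Xu\,\omega_{p_\theta}^n,
$$
see \cite{BB} and \cite{BBGZ}. Only the ball $|z|<r$ contributes to the
integral, and $u$ is plurisubharmonic there. If $p\leq q$ are bounded
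plurisubharmonic functions, then $(dd^cp)^n\leq(dd^cq)^n$ on the set
$\{p=q\}$, by Demailly's inequality for the Monge-Amp\`ere measure of a
maximum. Hence
$$
-\frac d{d\theta}\E(p_\theta)\leq
\frac1V\int_{|z|<r}(-u)(\omega+\theta dd^cu)^n.
$$
The measure $(dd^cu)^n$ has mass $a^n=V$ and is carried by a sphere where
$u=-R$. For $j<n$, the measure $(dd^cu)^j\wedge\omega^{n-j}$ gives the
ball of radius $t<r$ mass at most $a^j(\pi t^2)^{n-j}$. As
$-u\leq a\log(r^2/|z|^2)$, these terms are bounded independently of $R$.
So the right hand side is at most $\theta^nR+C$, and
$$
-\E(\varphi)\leq R/(n+1)+C.
$$
Adding this to \eqref{Lbound} proves the lemma.
\end{proof}

Now define, for $\varphi\in\P_R$,
$$
\Phi_R(\varphi)=\frac{\G(\varphi)}R+\kappa\,\frac{d(0,\varphi)^2}{R^2},
\qquad m(R)=\inf_{\P_R}\Phi_R.
$$
If $\varphi_s$ is a geodesic starting at $0$, with $\varphi_s\in\P_s$, then
$\Phi_s(\varphi_s)$ increases with $s$. This is because the first term is
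a difference quotient of a convex function, while the second is constant.
It follows that $m(R)$ is increasing. By Lemma \ref{test} and the bound
$d(0,\varphi)\leq R$, its limit $m$ satisfies
$$
-1\leq m\leq-\kappa<0.
$$
By a {\it ray} we mean a curve $\ell_s\in\P_s$, $s\geq0$, which is a
geodesic on every bounded interval.

\begin{prop}\label{ray}
There is exactly one ray $\ell$ with
$\lim_{s\to\infty}\Phi_s(\ell_s)\leq m$.
\end{prop}

\begin{proof}
Suppose that $\Phi_R\leq m(R)+\epsilon$ at two points $\varphi$ and
$\varphi'$ of $\P_R$. We join them by a bounded geodesic and evaluate
$\Phi_R$ at the midpoint. By the convexity of $\G$ and \eqref{mid},
$$
m(R)\leq m(R)+\epsilon-\frac{\kappa}{4R^2}\,d(\varphi,\varphi')^2.
$$
In view of \eqref{cone}, the geodesics from $0$ to $\varphi$ and
$\varphi'$ therefore satisfy
\be\label{close}
d(\varphi_s,\varphi'_s)\leq2s\sqrt{\epsilon/\kappa},\qquad 0\leq s\leq R.
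\ee
If two rays both have the property in the proposition, then \eqref{close}
applies to them for every $R$, with $\epsilon=m-m(R)$. Letting $R$ tend to
infinity we see that they coincide.

For the existence, choose for each integer $j\geq1$ a geodesic
$\varphi^j_s$, $0\leq s\leq j$, from $0$ to a point of $\P_j$ where
$\Phi_j\leq m+1/j$. Then
$$
\Phi_s(\varphi^j_s)\leq m+1/j,\qquad 0<s\leq j.
$$
For $i\leq j$ we can thus apply \eqref{close} to $\varphi^i$ and
$\varphi^j$, with $R=i$ and $\epsilon=m-m(i)+1/i$. It shows that
$\varphi^j_s$ is a Cauchy sequence in $\P_s$ for each fixed $s$. The limit
$\ell_s$ is a metric geodesic with bounded values, so it is a ray by
Theorem \ref{darvas}. Lower semicontinuity gives $\Phi_s(\ell_s)\leq m$
for all $s$.
\end{proof}

From now on $\ell$ is this ray. By Proposition \ref{convex} the slopes
$$
\sigma(z)=\lim_{s\to\infty}L_z(\ell_s)/s
$$
exist, and they lie in $[-1,0]$. They describe the singularities of the
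Legendre transforms
$$
\psi_\tau=\inf_{s>0}(\ell_s-\tau s),\qquad\tau\in\R.
$$
By Kiselman's minimum principle, \cite{Ki}, each $\psi_\tau$ is
$\omega$-psh or identically $-\infty$.

\begin{lma}\label{slope}
For every $\tau$ we have
$\{\sigma<\tau\}\subset N(\psi_\tau)\subset\{\sigma\leq\tau\}$.
\end{lma}

\begin{proof}
If $z\notin N(\psi_\tau)$, there is a holomorphic $f$ in $U$ with $f(0)=1$
and
$$
\int_U|f(w)|^2e^{-\pi|w|^2-\psi_\tau(z+w)}<\infty .
$$
Since $\ell_s\geq\psi_\tau+\tau s$, this gives $L_z(\ell_s)\geq\tau s-C$.
So $\sigma(z)\geq\tau$, which proves the first inclusion.

Next assume that $\sigma(z)>\tau$. For $w\in U$ and $0<|\zeta|<1$ put
$$
\Psi(w,\zeta)=\pi|w|^2+\ell_s(z+w)-\tau s,\qquad s=-\log|\zeta|^2.
$$
This is a plurisubharmonic function on a pseudoconvex domain. Let
$\zeta_0=e^{-s_0/2}$. There is a holomorphic $f$ in $U$ with $f(0)=1$ and
$$
\int_U|f|^2e^{-\Psi(\cdot,\zeta_0)}
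=e^{\tau s_0}/K_{\ell_{s_0}}(z)=:\epsilon,
$$
and $\epsilon$ tends to zero as $s_0$ tends to infinity. By the
Ohsawa-Takegoshi theorem, $f$ extends to a holomorphic function
$$
h(w,\zeta)=\sum_{k\in\Z}h_k(w)\zeta^k,\qquad
\int|h|^2e^{-\Psi}\leq C\epsilon.
$$
The weight is bounded for $1/4<|\zeta|<3/4$, so
$|h(0,\zeta)|^2\leq C'\epsilon$ on the circle $|\zeta|=1/2$, with $C'$
independent of $s_0$. Fix $s_0$ so large that $C'\epsilon<1$ and
$\zeta_0<1/2$. Since $h(0,\zeta_0)=1$, the maximum principle shows that
$h(0,\cdot)$ does not extend holomorphically across $\zeta=0$. Hence
$h_k(0)\neq0$ for some $k\leq-1$.

As $\Psi$ is radial in $\zeta$, Parseval's formula shows that
$|h_k|^2|\zeta|^{2k}e^{-\Psi}$ is integrable. In the variable $s$,
$|\zeta|^{2k}$ times area measure becomes
$\pi e^{-(k+1)s}ds\geq\pi\,ds$. Therefore
$$
\int_0^\infty e^{-\ell_s+\tau s}\,ds
$$
is integrable near $z$. Now $\ell_s$ is convex in $s$ and lies between
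$-s$ and $0$, so it has Lipschitz constant at most $1$ in $s$. The last
integral thus dominates a constant times
$\sup_se^{-\ell_s+\tau s}=e^{-\psi_\tau}$. Hence $z\notin N(\psi_\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let
$$
G=\{z\in X;\ \sigma(z)\leq\sigma(0)\}.
$$
For $z\in X$ consider the translated ray $\ell^z_s=\ell_s(\cdot+z)$.
Translations preserve $\E$ and $d$, and $L_0(\ell^z_s)=L_z(\ell_s)$. So
$$
\lim\Phi_s(\ell^z_s)=\lim\Phi_s(\ell_s)+\sigma(z)-\sigma(0).
$$
If $z\in G$, it follows from Proposition \ref{ray} that $\ell^z=\ell$.
Conversely, $\ell^z=\ell$ implies $\sigma(z)=\sigma(0)$. Thus $G$ is the
group of translations that fix $\ell$. It is not all of $X$, since then
each $\ell_s$ would be constant, and $\Phi_s(\ell_s)\geq0>m$.

As $\tau$ decreases to $\sigma(0)$, the functions $\psi_\tau$ increase and
the analytic sets $N(\psi_\tau)$ decrease. By Lemma \ref{slope} their
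intersection is $G$. A decreasing family of analytic subsets of a compact
manifold is eventually constant, so $N(\psi_\tau)=G$ for some
$\tau>\sigma(0)$. In particular $G$ is a closed complex subgroup and
$\psi_\tau\not\equiv-\infty$. Finally $\psi_\tau$ is $G$-invariant, since
$\ell$ is.
\end{proof}

\section{The projective case}

When $\Lambda$ is polarized we can replace $n+1$ by $n$, at the price of
giving up the invariance of $\psi$. The gain comes from the presence of
divisors.

\begin{thm}\label{proj}
Assume that $\Lambda$ is polarized and that $V>n^n$. Then there are a
complex subtorus $B\neq X$ and an $\omega$-psh function $\psi$ with
$N(\psi)=B$.
\end{thm}

Write $[\omega]=t\,c_1(L)$, where $L$ is very ample and $t>0$. We recall
the results of Blum and Jonsson, \cite{BJ}, that we need. Let
$N_k=h^0(kL)$. A basis $s_i$ of $H^0(kL)$ gives a {\it basis divisor}
$$
D=\frac1{kN_k}\sum_i{\rm div}(s_i)\sim_\Q L.
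$$
We consider nontrivial real valuations $v$ on $X$ with finite log
discrepancy $A(v)$. The maximum $S_k(v)$ of $v(D)$ over all basis divisors
is attained by any basis adapted to the filtration defined by $v$. It
converges to
$$
S(v)=\frac1{L^n}\int_0^\infty{\rm vol}(L;v\geq x)\,dx,
$$
which depends only on the numerical class of $L$. Let $\delta_k$ be the
largest number such that $\delta_kD$ is log canonical for all basis
divisors $D$. Theorems A, C and E of \cite{BJ} say that
$$
\lim\delta_k=\delta:=\inf_vA(v)/S(v),
$$
and that the infimum is attained. We call a valuation that attains it a
{\it minimizer}. Translates of minimizers are minimizers, since
translations preserve numerical classes.

For the order of vanishing at a point we have $A=n$ and, by counting jets,
${\rm vol}(L;v\geq x)\geq L^n-x^n$. Hence
\be\label{delta}
\delta\leq(n+1)/(L^n)^{1/n}.
\ee
We shall also use that any two filtrations of a finite dimensional vector
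space have a common adapted basis.

\begin{lma}\label{center}
There is a minimizer whose center is a complex subtorus $B\neq X$.
\end{lma}

\begin{proof}
Let $v_1$ and $v_2$ be minimizers, scaled so that $A(v_i)=1$, whose
centers $Z_1$ and $Z_2$ contain $0$. We claim that there is a minimizer
whose center contains $0$ and lies in $Z_1\cap Z_2$. This is proved for
log Fano pairs in \cite{Z}, and we repeat the argument.

Let $\mathfrak a_\bullet$ be a graded sequence of ideals. A non-klt center
of $\mathfrak a_\bullet$ is the center of a valuation with
$A(v)\leq v(\mathfrak a_\bullet)$. Lemma 3.2 of \cite{Z} states that if
$Z_1$ and $Z_2$ are non-klt centers that meet, and
$(X,\mathfrak a_\bullet)$ is klt outside their union, then $Z_1\cap Z_2$
is a union of non-klt centers. We apply this to
$$
\mathfrak a_j=\{f;\ v_1(f)\geq j,\ v_2(f)\geq j\},
$$
which is cosupported on $Z_1\cup Z_2$. We get a valuation $v$, with center
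as in the claim, such that $A(v)=1\leq v(\mathfrak a_\bullet)$. Then
$v(D)\geq\min(v_1(D),v_2(D))$ for every effective divisor $D$, as is seen
by taking high powers of a local equation at $0$. Using a basis adapted to
both $v_1$ and $v_2$ we find that $S_k(v)\geq\min(S_k(v_1),S_k(v_2))$. So
$S(v)\geq1/\delta$, and the claim follows.

Now let $B$ be the center of a minimizer, of least possible dimension.
After a translation we may assume that $0\in B$. For $b\in B$, the
translate $B-b$ is also such a center through $0$. By the claim,
$B\cap(B-b)$ has the same dimension as $B$, so $B-b=B$. Thus $B$ is an
irreducible closed subgroup. It is proper, being the center of a
nontrivial valuation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
Let $v$ and $B$ be as in the lemma. We remove from a basis divisor a part
that $v$ does not see, a device used for instance in \cite{LXZ}. Take
$H\in|L|$ with $0\notin H$, so that $v(H)=0$. Choose a basis of $H^0(kL)$
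adapted both to $v$ and to the filtration by the subspaces $H^0(kL-jH)$.
Its basis divisor can be written $h_kH+D_k$, where $D_k$ is effective and
$$
h_k=\frac1{kN_k}\sum_{j=1}^kN_{k-j}\longrightarrow\frac1{n+1}.
$$
Then $\delta_kD_k$ is log canonical, and $v(\delta_kD_k)=\delta_kS_k(v)$
tends to $A(v)$. Let $\chi_k$ be a potential of this divisor, so that
$$
dd^c\chi_k+c_k\omega=\delta_k[D_k],\qquad c_k=\delta_k(1-h_k)/t.
$$
By \eqref{delta},
$$
\lim c_k\leq\frac n{t(L^n)^{1/n}}=\frac n{V^{1/n}}<1.
$$

Take sections $g_j$ of some $qL$ that generate the ideal $\I_B$, and put
$\chi=\log\sum|g_j|^2$, with norms taken in a metric of curvature
$(q/t)\omega$. Fix $\eta>0$ with $n/V^{1/n}+\eta q/t<1$, and then
$0<\epsilon<1$ with $\epsilon A(v)<\eta\,v(\I_B)$. For $k$ large,
$$
\psi=(1-\epsilon)\chi_k+\eta\chi
$$
is $\omega$-psh, and
$$
(1-\epsilon)v(\delta_kD_k)+\eta\,v(\I_B)>A(v).
$$
The last inequality shows that $e^{-\psi}$ is not integrable near any
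point of $B$. Outside $B$ the function $\chi$ is locally bounded, and
$e^{-(1-\epsilon)\chi_k}$ is integrable because $\delta_kD_k$ is log
canonical. Hence $N(\psi)=B$.
\end{proof}

\section{The interpolation theorem}

We use the Weyl translations
$$
T_\mu f(z)=e^{\pi\langle z,\mu\rangle-\pi|\mu|^2/2}f(z-\mu),
$$
which satisfy
\be\label{weyl}
|T_\mu f(z)|^2e^{-\pi|z|^2}=|f(z-\mu)|^2e^{-\pi|z-\mu|^2}.
\ee
They show that a translate of an interpolating set is interpolating, with
the same constant. The first lemma is the usual application of
H\"ormander's estimate, cf.\ \cite{LW}.

\begin{lma}\label{horm}
Let $\Lambda$ be a lattice and let $\psi$ be periodic under a subgroup of
finite index in $\Lambda$. Assume that $\theta\pi|z|^2+\psi$ is
plurisubharmonic for some $\theta<1$, and that $N(\psi)$ is discrete and
contains $\Lambda$. Then $\Lambda$ is interpolating.
\end{lma}

\begin{proof}
Let $\chi$ be a cutoff function, equal to $1$ near $0$. We take its
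support in a ball so small that the translates of the ball by $\Lambda$
are disjoint and meet $N(\psi)$ only at their centers. Given
$c\in\ell^2(\Lambda)$, put $g=\sum c_\lambda T_\lambda\chi$. This function
has the required values on $\Lambda$. By \eqref{weyl} and periodicity,
$$
\int|g|^2e^{-\pi|z|^2}+\int|\dbar g|^2e^{-\pi|z|^2-\psi}\leq C\|c\|^2.
$$
The weight $\pi|z|^2+\psi$ has curvature at least $(1-\theta)\omega$. So we
can solve $\dbar u=\dbar g$ with
$\int|u|^2e^{-\pi|z|^2-\psi}\leq C\|c\|^2$. Near each point of $\Lambda$
the function $u$ is holomorphic, and it must vanish at that point since
$e^{-\psi}$ is not integrable there. As $\psi$ is bounded from above,
$f=g-u$ solves the interpolation problem.
\end{proof}

\begin{lma}\label{twostep}
Let $W$ be a $\Lambda$-subspace and let $\Lambda'$ be the orthogonal
projection of $\Lambda$ on $W^\perp$. If $\Lambda\cap W$ is interpolating
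in $W$ and $\Lambda'$ is interpolating in $W^\perp$, then $\Lambda$ is
interpolating.
\end{lma}

\begin{proof}
The points of $\Lambda$ above a given $\lambda'\in\Lambda'$ form a
translate of $\Lambda\cap W$. We interpolate the data at these points by a
function $g_{\lambda'}\in\F(W)$, with
$\sum\|g_{\lambda'}\|^2\leq C\|c\|^2$. Expand
$g_{\lambda'}=\sum_jb_{\lambda',j}e_j$ in an orthonormal basis of $\F(W)$.
For each $j$, let $f_j\in\F(W^\perp)$ interpolate the sequence
$b_{\lambda',j}$ on $\Lambda'$. Then $f=\sum f_j\otimes e_j$ has the
required values, and $\|f\|^2=\sum\|f_j\|^2\leq C'\|c\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{interp}]
We prove (i) and (ii) by induction on $n$, the case $n=0$ being trivial.
The hypothesis for $W=\C^n$ says that $V>(n+1)^n$, respectively $V>n^n$.
For some $\theta<1$ we can therefore apply Theorem \ref{main},
respectively Theorem \ref{proj}, to the form $\theta\omega$. (It has the
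standard shape after a dilation of the coordinates.) We get a
$\theta\omega$-psh function $\psi$ for which $N(\psi)$ is a proper
subgroup. Its identity component corresponds to a $\Lambda$-subspace
$W\neq\C^n$.

The lattice $\Lambda\cap W$ inherits the hypotheses, so it is
interpolating in $W$ by induction. By Lemma \ref{twostep} it remains to
see that $\Lambda'$ is interpolating in $W^\perp$.

In case (i), $\psi$ is invariant under $W$. Its restriction to $W^\perp$
is then $\Lambda'$-periodic, and fails to be integrable precisely on a
finite union of cosets of $\Lambda'$, including $\Lambda'$ itself. So
Lemma \ref{horm} applies.

In case (ii), $N(\psi)$ lifts to $\Lambda+W$. For $b\in W$ let
$\psi_b(z')=\psi(z'+b)$, $z'\in W^\perp$. By Fubini's theorem we can
choose $b$ so that $N(\psi_b)\subset\Lambda'$. The opposite inclusion
holds by the Ohsawa-Takegoshi theorem. Since $\Lambda$ is polarized and
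$W^\perp$ is the symplectic complement of $W$, the group
$\Lambda\cap W^\perp$ has full rank in $W^\perp$. Thus it has finite index
in $\Lambda'$. As $\psi_b$ is periodic under this group, Lemma \ref{horm}
applies again.

For (iii), note that restriction is a bounded map from $\F(\C^n)$ to
$\F(W)$. So $\Lambda\cap W$ is interpolating in $W$. An interpolating
lattice has covolume at least $1$ by the density theorem of Lindholm,
\cite{Li}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gabor}]
Let
$$
\Lambda=\{z;\ \Im\langle z,\gamma\rangle\in\Z
\text{ for all }\gamma\in\Gamma\}
$$
be the adjoint lattice. By the duality principle, see \cite{GK}, the Gabor
system of $\Gamma$ is a frame if and only if that of $\Lambda$ is a Riesz
sequence. The Bargmann transform maps the latter system, up to factors of
constant modulus, to the normalized reproducing kernels of $\F(\C^n)$ at
the points $\bar\lambda$. So it is a Riesz sequence if and only if
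$\bar\Lambda$, or equivalently $\Lambda$, is interpolating.

For a complex subspace $W$, the group $\Lambda\cap W$ is the adjoint in
$W$ of the projection of $\Gamma$ on $W$. Hence $W$ is a
$\Lambda$-subspace precisely when this projection is discrete, and
$|\Lambda\cap W|$ is then its density. Now apply Theorem \ref{interp}.
\end{proof}

\section{The Ito-Lozovanu conjecture}

Let $L$ be an ample line bundle on an abelian variety $X$, and let $\mu_b$
denote multiplication by $b$. The {\it basepoint-freeness threshold}
$\beta(L)$ of Jiang and Pareschi, \cite{JP}, is the infimum of the
positive rational numbers $a/b$ such that
\be\label{van}
H^1(X,\mu_b^*\I_0\otimes L^{ab}\otimes\alpha)=0
\ee
for general $\alpha\in{\rm Pic}^0(X)$. Caucci's theorem, \cite{Ca},
Theorem 1.1, says that $L$ has property $(N_p)$ if $\beta(L)<1/(p+2)$. So
Theorem \ref{syz} is a consequence of the following estimate.

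\begin{thm}\label{beta}
We have
$$
\beta(L)\leq\max_B\frac{d}{(L^d\cdot B)^{1/d}},
$$
where $B$ runs over the abelian subvarieties of dimension $d\geq1$.
\end{thm}

\begin{proof}
The maximum exists because the degrees are positive integers. Let $x=a/b$
be larger than the maximum. Write $X=\C^n/\Lambda$, with coordinates
chosen so that $[\omega]=x\,c_1(L)$. Then $\Lambda$ is polarized, and its
$\Lambda$-subspaces $W$ correspond to the abelian subvarieties $B$, with
$$
d!\,|\Lambda\cap W|=x^dL^d\cdot B.
$$
By the choice of $x$, Theorem \ref{interp} (ii) applies to
$\sqrt\theta\Lambda$ for some $\theta<1$. After rescaling we get an entire
function $f$ with
\be\label{lagr}
f(0)=1,\qquad f=0\text{ on }\Lambda\setminus\{0\},\qquad
|f(z)|^2\leq Ce^{\theta\pi|z|^2}.
\ee

Identify $\mu_b$ with the projection from $\C^n/b\Lambda$ to $X$. Then
$M=L^{ab}\otimes\alpha$ becomes a line bundle on $\C^n/b\Lambda$ with
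Chern class $[\omega]$. By the Appell-Humbert theorem there are unimodular
constants $\gamma(\mu)$ such that the operators $\gamma(\mu)T_\mu$ define
an action of $b\Lambda$ whose invariant entire functions are the sections
of $M$. For $\lambda\in\Lambda$ consider
$$
\sum_{\mu\in b\Lambda}\gamma(\mu)T_\mu T_\lambda f.
$$
By \eqref{weyl} and \eqref{lagr} the series converges locally uniformly.
Its sum is a section of $M$ that is nonzero at the class of $\lambda$ and
vanishes at all other points of $\Lambda/b\Lambda$. Thus $H^0(M)$ maps
onto the sections of $M$ over the reduced scheme $\mu_b^{-1}(0)$. Since
$H^1(M)=0$, this proves \eqref{van}, for every $\alpha$. Hence
$\beta(L)\leq x$.
\end{proof}

\section{A concluding remark on the constants}

One might hope that $\rho(\Lambda)>1$ is already sufficient for
interpolation, as it is in one variable. This is not so. Let
$X=\C^3/\Lambda$ be a simple abelian threefold with a polarization
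$[\omega]$ of type $(1,1,3)$. Then $|\Lambda|=3$, and $\C^3$ is the only
nonzero $\Lambda$-subspace, so
$$
\rho(\sqrt\theta\Lambda)=3^{1/3}\theta.
$$
Suppose that $\sqrt\theta\Lambda$ were interpolating for some $\theta<1$.
The last part of the proof of Theorem \ref{beta}, with $b=1$, would show
that every line bundle in the class $[\omega]$ has a section that does not
vanish at $0$. By translation, these bundles would have no base points at
all. But their sections form a space of dimension three, and three ample
divisors on a threefold always meet.

So no threshold for $\rho$ can be both necessary and sufficient: there are
interpolating product lattices with $\rho$ arbitrarily close to $1$, and
noninterpolating lattices with $\rho$ arbitrarily close to $3^{1/3}$. The
best sufficient threshold valid in all dimensions lies between $3^{1/3}$
and $e$. We do not know its value, nor whether the constant $d^d/d!$ in
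Theorem \ref{interp} (ii) suffices for all lattices.

\end{document}
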